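\documentclass[10pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\widehat{B}_N}
\newcommand{\HN}{\mathcal{H}_N}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Op}{\operatorname{Op}_N^{\mathrm{W}}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}
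\renewcommand{\hat}{\widehat}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Quantum unique ergodicity for the baker's map]{Quantum unique ergodicity for the quantized baker's map along explicit sequences of dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quantum unique ergodicity for the Balazs--Voros quantization of the baker's map along explicit sparse sequences of dimensions $N=2^k+m$: every sequence of eigenstates equidistributes in phase space. No randomness is added and no special eigenbasis is chosen. The result extends to all quasimodes of width $o(1/\log N)$, and this width is optimal. The proof follows the quantum evolution for arbitrarily many Ehrenfest times. The binary digits of $N$ give this evolution a light cone, on whose extreme rays the response to a perturbation can be computed. We also show that diffraction cannot trap states at the discontinuities.
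\end{abstract}

\maketitle

\section{Introduction}

When a classical system is ergodic, the quantum ergodic theorem says that most eigenstates of its quantization spread evenly over phase space in the semiclassical limit. A central problem of quantum chaos is whether, for a strongly chaotic system, \emph{all} of them do. This property is quantum unique ergodicity (QUE), conjectured by Rudnick and Sarnak for negatively curved manifolds \cite{RS}.

The known proofs of QUE for hyperbolic systems rely on algebraic structure. Hecke symmetries are used for arithmetic surfaces \cite{Lin} and for cat maps \cite{KR1}. For cat maps, the exact form of Egorov's theorem also gives QUE along subsequences of Planck's constant, first sparse ones \cite{DGI} and then ones of density one \cite{KR2}, while along other subsequences QUE is false \cite{FND}. Without such structure, the classical-quantum correspondence is available only up to about the Ehrenfest time. This range gives entropy and support restrictions on the limit measures \cite{An,DJ}, but has not identified them. See \cite{No} for a recent survey.

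We consider the baker's map of the torus $\T^2=\R^2/\Z^2$,
\[
B(q,p)=\Big(2q-\lfloor 2q\rfloor,\ \frac{p+\lfloor 2q\rfloor}{2}\Big),\qquad (q,p)\in[0,1)^2 .
\]
Its standard quantization, due to Balazs and Voros \cite{BV}, is defined for even $N=(2\pi\hbar)^{-1}$ as the unitary
\begin{equation}\label{eqn:bv}
\B=\hat F_N^{-1}\begin{pmatrix}\hat F_{N/2}&0\\0&\hat F_{N/2}\end{pmatrix},
\qquad (\hat F_N)_{xy}=N^{-1/2}e^{-2\pi ixy/N},
\end{equation}
on $\HN\cong\C^N$. Its Egorov theorem is not exact, because the discontinuities diffract, and it has no known Hecke operators. Numerically its spectrum is simple \cite{SVG}.

Quantum ergodicity for $\B$ was proved by Degli Esposti, Nonnenmacher and Winn \cite{DNW}, following \cite{DBDE}. Shou \cite{Shou}, whose paper is our starting point, proved that most eigenstates in any spectral arc $I$ with $|I|\log N\to\infty$ equidistribute, as do random combinations of them. These results allow exceptional eigenstates. For the solvable Walsh quantization, exceptional eigenstates exist \cite{AN}, although random eigenbases have none \cite{Shou}. For $\B$ itself, multifractal eigenstates have been observed numerically when $N$ is a power of two \cite{ML}. As far as we know, QUE for $\B$ had not been proved or disproved along any sequence of $N$.

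In this article we prove QUE for $\B$ along explicit sequences $N=2^k+m$, in which $m$ can grow as slowly as desired. To our knowledge this is the first QUE theorem for a standard deterministic quantization of a hyperbolic system that uses neither Hecke symmetries nor an exact Egorov theorem. The sequences are very sparse, and QUE along all even $N$ remains open.

\subsection{Outline}
Section~\ref{sec:main} states the results. Section~\ref{sec:setup} sets up notation and states three intermediate propositions. Section~\ref{sec:ehr} describes the evolution over one Ehrenfest time, Sections~\ref{sec:cone}--\ref{sec:quasi} prove the three propositions, and Section~\ref{sec:que} deduces the main results.

\section{Main results}\label{sec:main}

\subsection{Quantum unique ergodicity}
Set $h_1=2$ and $h_{i+1}=(h_i^3)!$.

\begin{defn}\label{def:adm}
A sequence of even integers $N$ is \emph{admissible} if its terms have the form
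\begin{equation}\label{eqn:N}
N=2^k+m,\qquad m=2s+3\sum_{1\le i\le d\le D}2^{\,h_iS^{2d-1}+(h_{d+1}-h_i^2)S^{2d}},
\end{equation}
where the integers $D,S,s,k$ satisfy
\[
D\to\infty,\qquad S\ge h_{2D},\qquad |s|\le h_D,\qquad k\ge S^{2D+1}.
\]
\end{defn}

One example is $S=h_{2D}$, $s=0$, $k=S^{2D+1}$, for $D=1,2,\dots$. We write $\Op(a)$ for the Weyl quantization of an observable $a$, recalled in Section~\ref{subsec:states}.

\begin{thm}[QUE]\label{thm:que}
Let $N$ run through an admissible sequence, and let $\psi_N\in\HN$ be any normalized eigenvectors of $\B$. Then
\begin{equation}\label{eqn:que}
\lim_{N\to\infty}\langle\psi_N,\Op(a)\psi_N\rangle=\int_{\T^2}a(q,p)\,dq\,dp\qquad\text{for all }a\in C^\infty(\T^2).
\end{equation}
More generally, \eqref{eqn:que} holds for any unit vectors satisfying, for some $\theta_N\in\R$,
\begin{equation}\label{eqn:quasi}
\|(\B-e^{i\theta_N})\psi_N\|=o(1/\log N).
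\end{equation}
\end{thm}

\begin{rmk}
\begin{enumerate}[(i)]
\item The parameter $k$ is only bounded from below. So for any function $\Phi(k)\to\infty$, there are $0<m_k\le\Phi(k)$, defined for all large $k$, such that QUE holds along $2^k+m_k$.
\item By varying $s$, one obtains a QUE sequence containing arbitrarily long blocks of consecutive even integers. In particular, no congruence condition on $N$ beyond evenness is involved.
\item The proof gives no rate in \eqref{eqn:que}, and it says nothing about $N=2^k$.
\end{enumerate}
\end{rmk}

\subsection{Spectral windows and time averages}
Let $P_I$ be the spectral projection of $\B$ for an arc $I$. Part (i) below concerns arcs shorter than those in \cite{Shou}, and applies to every state in them. Part (ii) says that every initial state equidistributes on average over any time span much longer than the Ehrenfest time $\log_2N$.

\begin{cor}\label{cor:main}
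Let $N$ run through an admissible sequence, and let $a\in C^\infty(\T^2)$ have mean zero.
\begin{enumerate}[(i)]
\item If $|I(N)|\log N\to0$, then $\|P_{I(N)}\Op(a)P_{I(N)}\|\to0$.
\item If $T/\log N\to\infty$, then $\big\|\frac1T\sum_{t=0}^{T-1}\B^{-t}\Op(a)\B^{t}\big\|\to0$.
\end{enumerate}
\end{cor}

The width in \eqref{eqn:quasi} cannot be enlarged to $\kappa/\log N$ for any fixed $\kappa>0$; see Remark~\ref{rmk:sharp}.

\section{Background and proof outline}\label{sec:setup}

All limits are along an admissible sequence, and we usually suppress the dependence on $N$. For large $N$ we have $0<m=2^{o(k)}$. We write $e(t)=e^{2\pi it}$, $\T=\R/\Z$, and $|t|_\T=\operatorname{dist}(t,\Z)$. The binary digits of $q\in[0,1)$ are $\epsilon_1(q),\epsilon_2(q),\dots$, and $\epsilon_i(q)=0$ for $i\le0$. Error terms for vectors are measured in $L^2$. Constants $C,c>0$ may depend on any fixed parameters.

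\subsection{States as trigonometric polynomials}\label{subsec:states}
We identify $(\psi_x)\in\C^N$ with the function
\[
\psi(q)=\sum_{\xi=0}^{N-1}(\hat F_N\psi)_\xi\, e(\xi q),\qquad\text{so that }\psi_x=N^{-1/2}\psi(x/N).
\]
This embeds $\HN$ isometrically in $L^2(\T)$, and the frequency $\xi$ represents the momentum $\xi/N$. Let $\pi_Ng$ be the element of $\HN$ that agrees with $g$ on $N^{-1}\Z$. On absolutely convergent Fourier series, $\pi_N$ reduces frequencies modulo $N$. The Weyl quantization is defined through Fourier expansion by
\[
\Op\big(e(lq+l'p)\big)f=e(ll'/2N)\,\pi_N\big(e(lq)f(q+l'/N)\big).
\]

For a word $u\in\{0,1\}^T$, put
\[
q_u=\sum_{i=1}^Tu_i2^{-i},\qquad \bar u=\sum_{i=1}^Tu_i2^{i-1},\qquad I_u=q_u+[0,2^{-T}),
\]
and let $g_u(y)=2^{-T/2}g(q_u+2^{-T}y)$ for $y\in[0,1)$, extended periodically. Then $\|g\|^2=\sum_u\|g_u\|^2$. In this notation \eqref{eqn:bv} reads
\begin{equation}\label{eqn:Bpi}
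\B\pi_Ng=\pi_{N/2}\,g_0+e(Ny/2)\,\pi_{N/2}\,g_1 .
\end{equation}
Dropping the interpolations gives the transfer operator $\cL g=g_0+e(Ny/2)g_1$. Since $N$ is even, the phase collected at the $i$th step by a point $q\in I_u$ is $e(Nu_i2^{i-1}q)$. Hence
\begin{equation}\label{eqn:LT}
\cL^Tg(y)=\sum_{u\in\{0,1\}^T}e\big(N\bar u(q_u+2^{-T}y)\big)g_u(y),\qquad \cL^T\big(H(2^Tq)g\big)=H\,\cL^Tg
\end{equation}
for bounded functions $H$ on $\T$. This is the semiclassical propagator of the physics literature \cite{OS,DDS,SV}.

\subsection{The binary digits of $N$}
Let $\Lambda=\Z^{2D}$ and $\iota(\lambda)=\sum_{i=1}^{2D}\lambda_iS^i$. For $1\le i\le d\le D$, let $r_{d,i}\in\Lambda$ have entries $(h_i,\,h_{d+1}-h_i^2)$ in the coordinates $2d-1,2d$, and zeros elsewhere. Let $\cR$ consist of these vectors and $0$. Then \eqref{eqn:N} becomes
\begin{equation}\label{eqn:m}
m=\sum_{r\in\cR}m_r2^{\iota(r)},\qquad m_0=2s,\quad m_r=3\ \ (r\neq0).
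\end{equation}
The vectors $r_{d,i}$ were chosen for the following two properties.

\begin{lem}\label{lem:taps}
\begin{enumerate}[(i)]
\item For each $r\in\cR\setminus\{0\}$ there is a linear form $\omega$ on $\Lambda$ with $\omega(r)=1$ and $0\le\omega(r')<1$ for all other $r'\in\cR$.
\item For each $d$, a homomorphism $\Lambda\to\T$ takes any given nonzero value on at most three of $r_{d,1},\dots,r_{d,d}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) For $r=r_{d,i}$ take $\omega(\lambda)=(2h_i\lambda_{2d-1}+\lambda_{2d})/(h_{d+1}+h_i^2)$. It vanishes at $r_{d',j}$ for $d'\ne d$, and $\omega(r_{d,j})=1-(h_i-h_j)^2/(h_{d+1}+h_i^2)$.

(ii) Suppose the values at $r_{d,i},r_{d,j},r_{d,l}$ agree, where $i<j<l$. The differences of these vectors generate a sublattice of $\Z^2$ of index $\Delta=(h_j-h_i)(h_l-h_i)(h_l-h_j)\le h_l^3$, and the homomorphism vanishes on it. If $l<l'\le d$, then $\Delta$ divides both $h_{l'}$ and $h_{d+1}$. So $r_{d,l'}$ lies in the sublattice, and the value there is zero.
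\end{proof}

\subsection{A unitary model for one Ehrenfest time}
Given an integer $1\le v<k/4$, set
\begin{equation}\label{eqn:param}
\delta=2^{-v},\qquad w=4v,\qquad K=k-w .
\end{equation}
Every integer has a unique representation
\begin{equation}\label{eqn:xi}
\xi=\zeta+2^w\bar u+2^kl,\qquad -2^{2v}\le\zeta<2^w-2^{2v},\quad u\in\{0,1\}^K,\quad l\in\Z .
\end{equation}
We call $u$ the \emph{word of $\xi$}. Define $W$ on $L^2(\T)$ by
\begin{equation}\label{eqn:W}
\hat{Wf}(\xi)=\int_0^1e\big(m\bar u(q_u+2^{-K}y)\big)f_u(y)\,e\big(-(\zeta+2^wl)y\big)\,dy .
\end{equation}
For fixed $u$, the number $\zeta+2^wl$ runs once through $\Z$. So $W$ is unitary, and
\begin{equation}\label{eqn:mass}
\sum_{\xi\text{ with word }u}|\hat{Wf}(\xi)|^2=\int_{I_u}|f|^2 .
\end{equation}
We will see that $W$ approximates $\B^K$ on states that avoid the discontinuities.

\subsection{Outline for Theorem~\ref{thm:que}}
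One can regard the digits of $q$ as a chain of spins and $W$ as one period of a circuit acting on them; compare \cite{SC,AVC}. By \eqref{eqn:m}, the phase in \eqref{eqn:W} couples digits at the distances $\iota(r)$. Widely separated groups of digits therefore interact like the sites of the lattice $\Lambda$, and a perturbation spreads within a cone. Inside the cone we have no formula for its effect. On an extreme ray, however, a translation of $q$ arrives as a translation of $q$. Below, $\E_j$ denotes the average over $j\in J$.

\begin{prop}[response on the light cone]\label{prop:cone}
Fix $\eta>0$, $n\ge0$, $r=r_{d,i}$, and $a,z\in\Z[\frac12]$. Let $v$ be arbitrary, and let $J$ be an interval of at least $\eta k$ integers contained in $[\eta k,\,K-(n-1)w-\eta k]$. Let $\varphi\in L^2(\T)$ with $\|\varphi\|\le2$, and put $\varphi^j(q)=\varphi(q-z2^{-j})$ and $j^*=j+nw-n\iota(r)$. Then
\[
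\E_j\int e(a2^{j^*}q)\,|W^n\varphi^j|^2\,dq=e\big((-3)^naz\big)\;\E_j\int e(a2^{j^*}q)\,|W^n\varphi|^2\,dq+o(1).
\]
\end{prop}

That correlations become computable at the edge of a light cone is known for dual-unitary circuits and kicked spin chains in the infinite temperature state \cite{BKP,GBAWG}. Here the state $\varphi$ is arbitrary, and we must deal with carries, which can travel along long runs of equal digits.

To replace $\B^K$ by $W$, we have to show that eigenstates avoid the discontinuities. The difficulty is the fixed point $(0,0)$, which lies on them. Let $R_\eta$ be the projection in $\HN$ onto the frequencies with $|\xi/N|_\T\le N^{-\eta}$.

\begin{prop}[no return to the discontinuity]\label{prop:return}
For fixed $\eta\in(0,1)$ and $M\ge1$, there are integers $1\le K\le k$ such that $\|R_\eta\B^{nK}R_\eta\|\to0$ for $1\le n\le M$.
\end{prop}

\begin{prop}[quasimodes in the model]\label{prop:quasi}
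Let $\psi$ be unit vectors satisfying \eqref{eqn:quasi}.
\begin{enumerate}[(i)]
\item There is a choice of $v=o(k)$ for which $W\psi=e^{iK\theta}\psi+o(1)$.
\item For $a\in C^\infty(\T^2)$, uniformly in $k/3\le j\le2k/3$,
\[
\langle\psi,\Op(a)\psi\rangle=\int_0^1a\big(0.\epsilon_{j+1}\epsilon_{j+2}\cdots,\ 0.\epsilon_j\epsilon_{j-1}\cdots\big)\,|\psi(q)|^2\,dq+o(1).
\]
\end{enumerate}
\end{prop}

The theorem then follows by positivity. A singular measure overlaps very little with most of its translates. By Proposition~\ref{prop:cone}, the singular part of a limit measure therefore cannot recur along any extreme ray. On the other hand, Lemma~\ref{lem:taps}(ii) makes the union of the rays a van der Corput set in the sense of \cite{KM}, which forces recurrence. The use of positive definiteness in this last step is the classical one from \cite{KM}.

\section{Time evolution of $\B$ up to the Ehrenfest time}\label{sec:ehr}

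In this section $v\ge\eta k$ for a fixed $\eta>0$. Let $\chi=\chi_\delta:\T\to[0,1]$ be smooth, equal to $0$ for $|y|_\T\le\delta/2$ and to $1$ for $|y|_\T\ge\delta$, with $\chi^{(j)}=\cO_j(\delta^{-j})$. The first lemma is a variant of the wave packet propagation in \cite{DNW}.

\begin{lem}\label{lem:prop}
Let $0\le T\le K$. Suppose $f\in\HN$ has $\|f\|\le1$ and frequencies in $[\delta N/2,(1-\delta/2)N]$, and put $g=\chi(2^Tq)f$. Then
\[
\|\B^Tf-\cL^Tg\|\le\|f-g\|+\cO(N^{-\infty}).
\]
Moreover, up to $\cO(N^{-\infty})$, the $u$th term of $\cL^Tg$ in \eqref{eqn:LT} has frequencies in $2^{-T}N(\bar u+[\delta/4,1-\delta/4])$.
\end{lem}
\begin{proof}
We show that $\pi_Ng=g+\cO(N^{-\infty})$ and $\B^T\pi_Ng=\cL^Tg+\cO(N^{-\infty})$; the inequality then follows from unitarity. Polynomially many errors of this size can be summed. So we may assume $g=\one_{I_u}\chi(2^Tq)e(\xi q)$ for one word $u$ and one allowed frequency $\xi$.

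For $0\le t\le T$, the function $\cL^tg$ is a bounded multiple of $e(\xi_ty)$ times a single bump of $\chi(2^{T-t}y)$, where $\xi_t=2^{-t}(\xi+N\,\overline{u_1\cdots u_t})$. Its Fourier coefficients decay rapidly away from $\xi_t$, on the scale $2^{T-t}/\delta$. The point $\xi_t$ lies in $[0,N]$ at distance at least $2^{-t}\delta N/2$ from the endpoints, and this exceeds that scale by a factor of at least $\delta^{-2}/2\ge N^{\eta}$. Thus the coefficients outside $[0,N)$ have $\ell^1$ norm $\cO(N^{-\infty})$.

For $t<T$, the same reasoning applies to $(\cL^tg)_0$ and $(\cL^tg)_1$, with $\xi_t/2$ and $[0,N/2)$. Each interpolation in \eqref{eqn:Bpi} therefore costs $\cO(N^{-\infty})$, and we iterate. The case $t=T$ gives the last assertion.
\end{proof}

\begin{lem}\label{lem:LW}
Suppose that for each $u\in\{0,1\}^K$, the function $f_u$ is on $[0,1)$ a linear combination of exponentials $e(ty)$ with $-1\le t\le(1-\delta/4)2^w$, whose coefficients have $\ell^1$ norm at most $N$. Then $g=\chi(2^Kq)f$ satisfies $\cL^Kg=Wg+\cO(N^{-\infty})$.
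\end{lem}
\begin{proof}
Let $G_u(y)=e(m\bar u(q_u+2^{-K}y))\chi(y)f_u(y)$. Since $2^kq_u\in\Z$, \eqref{eqn:LT} gives $\cL^Kg=\sum_ue(2^w\bar uy)G_u$. The phase in $G_u$ moves frequencies up by at most $m=2^{o(k)}$, and $\chi$ spreads them on the scale $2^v$. So, up to $\cO(N^{-\infty})$, the frequencies of $G_u$ lie in the range of $\zeta$ in \eqref{eqn:xi}. For these frequencies the formula agrees with \eqref{eqn:W}.
\end{proof}

Call a sequence of unit vectors $f\in\HN$ \emph{regular} if
\begin{equation}\label{eqn:reg}
\sum_{\xi\notin[\delta N,(1-\delta)N]}|\hat f(\xi)|^2\to0\qquad\text{and}\qquad\int_{|2^Kq|_\T\le\delta}|f|^2\,dq\to0 .
\end{equation}
Applying both lemmas to the truncation of $f$ to the frequencies in $[\delta N,(1-\delta)N]$, we get
\begin{equation}\label{eqn:BW}
\B^Kf=Wf+o(1)\qquad\text{for regular }f.
\end{equation}

\section{Response on the light cone, Proof of Proposition~\ref{prop:cone}}\label{sec:cone}

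\subsection{Tame quantities and the induction hypothesis}
Call an $N$-dependent quantity $L$ \emph{tame} if $|L|\le h_{D+C}$ for some constant $C$. Sums, products and exponentials of tame quantities are tame. Write $A\approx A'$ if $L(A-A')\to0$ for every tame $L$. Since $k\ge S\ge h_{2D}$, we have $1/S\approx0$ and $1/k\approx0$.

A relation $\approx$ that holds for every tame choice of some parameters holds uniformly over parameters with a given tame bound, as one sees by choosing the worst parameters for each $N$. Such relations can therefore be summed against coefficients of tame $\ell^1$ norm.

A family $\ba=(a_\lambda)_{\lambda\in\Lambda}$ is \emph{tame} if, for some tame integer $L$, we have $a_\lambda\in2^{-L}\Z\cap[-L,L]$ for all $\lambda$ and $a_\lambda=0$ for $|\lambda|>L$. Only sites $\lambda$ of tame size will occur. For these, $\iota(\lambda)=o(k)$, and distinct sites have values of $\iota$ at least $S$ apart.

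At stage $t\in\{0,\dots,n\}$ we use the base position $j_t=j+tw$, and set
\[
\alpha_t(\ba)=\sum_\lambda a_\lambda2^{j_t+\iota(\lambda)}\in\Z,\qquad
\beta_t(\bb)=\sum_\lambda b_\lambda2^{-j_t-\iota(\lambda)},\qquad
x^\lambda_i=\epsilon_{j_t+\iota(\lambda)+i}(q).
\]
For a bounded function $F$ of $j$ and $q$, define
\[
[F;\ba,\bb]_t=\E_j\int F\;e\big(\alpha_t(\ba)q\big)\;(W^t\varphi)(q)\;\overline{(W^t\varphi)(q+\beta_t(\bb))}\,dq .
\]
Define $[F;\ba,\bb]'_t$ in the same way, with $\varphi^j$ in place of $\varphi$. With $\omega$ from Lemma~\ref{lem:taps}(i), let
\[
C_t=\{\lambda:\omega(\lambda)<-t\}\cup\{-tr\},\qquad z_t=(-3)^tz .
\]
We prove by induction on $t$ that, for $F=1$,
\begin{equation}\label{eqn:ind}
[F;\ba,\bb]'_t\approx e(z_ta_{-tr})\,[F;\ba,\bb]_t\qquad\text{for all tame $\ba,\bb$ supported in }C_t .
\end{equation}
The proposition is the case where $t=n$, $\bb=0$, and $\ba$ is supported at $-nr$.

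For $t=0$, the translation multiplies the integral by $e(z\sum_\lambda a_\lambda2^{\iota(\lambda)})$. The terms with $\iota(\lambda)>0$ are integers, and those with $\iota(\lambda)<0$ sum to $\approx0$. This gives \eqref{eqn:ind}.

Now assume \eqref{eqn:ind} for $F=1$ at a stage $t<n$. We call the sites of $C_t\setminus\{-tr\}$ \emph{free}, and abbreviate $\alpha=\alpha_t$, $\beta=\beta_t$.

\subsection{Long runs rarely begin near a free site}
For tame integers $\rho\ge1$ and $\rho'\ge4\rho$, let $Y(\rho,\rho')$ be the set of binary sequences $(x_i)$ that are constant on $\rho\le i\le\rho'$, but not on $-\rho\le i\le\rho'$. We claim that for free $\lambda$,
\begin{equation}\label{eqn:ends}
\big[\one_{Y(\rho,\rho')}(x^\lambda);0,0\big]_t+\big[\one_{Y(\rho,\rho')}(x^\lambda);0,0\big]'_t\le C\rho/\rho' .
\end{equation}
If $x^\lambda\in Y(\rho,\rho'-1)$, then a maximal run of at least $\rho'/2$ equal digits of $q$ begins within distance $\rho$ of position $j_t+\iota(\lambda)$. For fixed $q$, the beginnings of such runs are $\rho'/2$ apart, so this happens for a fraction $\cO(\rho/\rho')$ of $j\in J$. Since $W^t\varphi$ does not depend on $j$, the unprimed bracket of $\one_{Y(\rho,\rho'-1)}(x^\lambda)$ is $\cO(\rho/\rho')$.

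To pass to the primed bracket, consider
\[
y_\lambda=2^{j_t+\iota(\lambda)-\rho-1}q\bmod1=0.x^\lambda_{-\rho}x^\lambda_{-\rho+1}\cdots .
\]
A character of tame degree in the variables $y_\lambda$, $\lambda$ free, equals $e(\alpha(\ba')q)$ for a tame $\ba'$ supported on free sites. So \eqref{eqn:ind} holds when $F$ is such a character. By Fej\'er approximation, it also holds when $F$ is a bounded function of these variables with tame Lipschitz constant.

Apart from endpoints, $x^\lambda\in Y(\rho,\rho')$ means precisely that
\begin{equation}\label{eqn:Y}
y_\lambda\text{ is within }2^{-\rho-\rho'-1}\text{ of a \emph{nonzero} point of }2^{-2\rho}\Z/\Z .
\end{equation}
Hence there is a function of $y_\lambda$ with tame Lipschitz constant between $\one_{Y(\rho,\rho')}$ and $\one_{Y(\rho,\rho'-1)}$. This proves \eqref{eqn:ends}.

\subsection{Functions of digits}
Call $F$ \emph{balanced} if it has the following properties.
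\begin{itemize}
\item It is bounded by $1$, and it depends only on the blocks $(x_i^\lambda)_{-\rho\le i<\rho}$ at free sites with $|\lambda|\le\rho$, for some tame $\rho$.
\item Its value does not change when a block $0\cdots0$ is replaced by $1\cdots1$.
\end{itemize}
Such an $F$ is a step function of the $y_\lambda$ with no jump across $y_\lambda=0$. Mollify it in each variable with a bump of radius $2^{-\rho-\rho'-1}$. The result has tame Lipschitz constant, and by \eqref{eqn:Y} it equals $F$ unless some $x^\lambda\in Y(\rho,\rho')$. By \eqref{eqn:ends} and Cauchy--Schwarz, both brackets change by at most $(L/\rho')^{1/2}$, where $L$ is tame and independent of $\rho'$. Since $\rho'$ is an arbitrary tame number, \eqref{eqn:ind} holds for balanced $F$.

Next let $u$ be the word formed by the first $K$ digits of $q$. If $2^{\rho-1}b\in\Z$, then
\[
e\big(b\,2^{-j_t-\iota(\lambda)}\bar u\big)=e\Big(b\sum_{-\rho\le i<\rho}x_i^\lambda2^{i-1}\Big)+\cO(|b|2^{-\rho}).
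\]
On both constant blocks the right side is $1+\cO(|b|2^{-\rho})$. So for free $\lambda$, the left side is within $\cO(|b|2^{-\rho})$ of a balanced function. Again $\rho$ is an arbitrarily large tame number, and we conclude that \eqref{eqn:ind} holds for
\begin{equation}\label{eqn:class}
F=F_0\cdot e\big(\beta(\bd)\bar u\big),\qquad F_0\text{ balanced},\quad\bd\text{ tame and supported on free sites}.
\end{equation}

\subsection{One application of $W$}
Let $\ba,\bb$ be tame and supported in $C_{t+1}$, which consists of free sites. Let $f$ denote either $W^t\varphi$ or $W^t\varphi^j$. By Parseval's identity, the corresponding bracket at stage $t+1$, with $F=1$, is
\begin{equation}\label{eqn:next}
\E_j\sum_\xi\hat{Wf}(\xi)\,\overline{\hat{Wf}(\xi')}\;e\big(-2^{-w}\beta(\bb)\xi'\big),\qquad\xi'=\xi+2^w\alpha(\ba).
\end{equation}
The words $u,u'$ of $\xi,\xi'$ satisfy $\bar u'\equiv\bar u+\alpha(\ba)\pmod{2^K}$. Since $2^K\beta(\bb)\in\Z$ and $\beta(\bb)\approx0$, the last factor in \eqref{eqn:next} is $\approx e(-\beta(\bb)\bar u')$, uniformly in $\xi$.

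\emph{Carries.} Choose a tame $\rho_0$ with $a_\lambda\in2^{-\rho_0}\Z$ and $|a_\lambda|<2^{\rho_0-1}$ for all $\lambda$, and let $\rho_1\ge4(\rho_0+1)$ be tame. Write $x^\lambda$ and $x'^\lambda$ for the digits of $u$ and $u'$ around the site $\lambda$. Adding $\alpha(\ba)$ to $\bar u$ means adding $a_\lambda$ to $\sum_ix^\lambda_i2^{i-1}$ at each site, and this sends a carry of $0$ or $\pm1$ into position $\rho_0$. Call $u$ \emph{good} if $x^\lambda$ is nonconstant on $[\rho_0,\rho_1]$ for every $\lambda\in\operatorname{supp}\ba$. For a good word, every carry is absorbed within $[\rho_0,\rho_1]$.

Suppose $u$ is not good, and take the offending site $\lambda$ with the least $\iota(\lambda)$. No carry reaches it from the earlier sites. Both $x^\lambda$ and $x'^\lambda$ are constant on $[\rho_0+1,\rho_1]$. They agree at $-\rho_0$, and they differ somewhere in $(-\rho_0,\rho_0)$ because $a_\lambda\ne0$. So at least one of them lies in $Y(\rho_0+1,\rho_1)$. By \eqref{eqn:mass}, \eqref{eqn:ends} and Cauchy--Schwarz, the words that are not good contribute at most $(L_0/\rho_1)^{1/2}$ to \eqref{eqn:next}, where $L_0$ is tame and independent of $\rho_1$.

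\emph{Good words.} For good $u$ we have $\bar u'=\bar u+\alpha(\ba)$, and $\xi,\xi'$ have the same $\zeta$ and $l$ in \eqref{eqn:xi}. Also $q_{u'}=q_u+\beta(\bc)$, where
\[
c_\lambda=\sum_{-\rho_0<i\le\rho_1}(x_i'^\lambda-x_i^\lambda)2^{-i}.
\]
This family $\bc$ is tame, is supported in $\operatorname{supp}\ba$, and takes tamely many values. Let $G_\bc$ be the set of good words giving the value $\bc$. Its indicator is balanced, since it depends only on the sites of $\operatorname{supp}\ba$ and vanishes when a sufficiently long block at one of them is constant.

Summing over $\zeta$ and $l$ in \eqref{eqn:W}, we find
\[
\sum_{\xi\text{ with word }u}\hat{Wf}(\xi)\overline{\hat{Wf}(\xi')}
=\int_{I_u}e\big(m\bar uq-m\bar u'(q+\beta(\bc))\big)\,f(q)\,\overline{f(q+\beta(\bc))}\,dq .
\]
The phase is $e(-m\alpha(\ba)q-m\beta(\bc)\bar u')$. By \eqref{eqn:m}, $m\alpha(\ba)=\alpha(\ba^*)$ and $m\beta(\bc)=\beta(\bc^*)$ for the tame families
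\[
a^*_\lambda=\sum_{r'\in\cR}m_{r'}a_{\lambda-r'},\qquad c^*_\lambda=\sum_{r'\in\cR}m_{r'}c_{\lambda+r'} .
\]
Thus, apart from the error $(L_0/\rho_1)^{1/2}$,
\begin{equation}\label{eqn:step}
[1;\ba,\bb]_{t+1}\approx\sum_\bc e\big(-\alpha(\ba)\beta(\bb+\bc^*)\big)\,\Big[\one_{G_\bc}\,e\big(-\beta(\bb+\bc^*)\bar u\big);\,-\ba^*,\,\bc\Big]_t .
\end{equation}
The same formula holds for the primed brackets. The coefficients do not depend on $j$.

We now use Lemma~\ref{lem:taps}(i). It shows that $C_{t+1}-\cR$ consists of free sites, so $\bb+\bc^*$ is supported on free sites. It also shows that $C_{t+1}+\cR\subset C_t$, so $\ba^*$ is supported in $C_t$. Finally, $-tr-r'\in C_{t+1}$ only for $r'=r$, so
\[
a^*_{-tr}=3a_{-(t+1)r}.
\]
By \eqref{eqn:ind} for the class \eqref{eqn:class}, each primed term on the right of \eqref{eqn:step} is $\approx e(-3z_ta_{-(t+1)r})$ times the unprimed one. Since $\rho_1$ is an arbitrary tame number, we obtain \eqref{eqn:ind} for $F=1$ at stage $t+1$. \qed

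\section{Diffraction at the fixed point, Proof of Proposition~\ref{prop:return}}\label{sec:corner}

\subsection{The operator at zero momentum}
Let $P_+$ and $P_-$ project onto the nonnegative and the negative frequencies. On $L^2(\T)$ define
\[
Zf=P_+f_0+P_-f_1,\qquad Z'f=P_-f_0+P_+f_1,\qquad\text{so that}\quad\|Zf\|^2+\|Z'f\|^2=\|f\|^2 .
\]
For a state with momentum near $0$, the operator $Z$ will give the part that stays near $0$, and $Z'$ the part that moves to $1/2$. Both are bounded on $H^\sigma(\T)$ for $0\le\sigma<1/2$, because indicators of intervals are multipliers of these spaces. The corner was studied semiclassically in \cite{SV}. What we need is the following bound, which says that diffraction hardly slows the classical contraction of momenta.

\begin{lem}\label{lem:Z}
For every $\kappa\in(0,1)$ there are $\sigma\in(0,1/2)$ and $C$ such that $\|Z^t\|_{H^\sigma\to H^\sigma}\le C2^{-(1-\kappa)\sigma t}$ for all $t\ge0$.
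\end{lem}
\begin{proof}
Let $0<\sigma<1/6$ and $c_\sigma=2^{-\sigma}(1-4\sin^2\pi\sigma)^{-1/2}$. Write $|f|_\sigma=\||\xi|^\sigma\hat f\|$, both on $\R$ and on $\T$.

\emph{Step 1: an inequality on the line.} For $f\in H^\sigma(\R)$, put $f^\pm=\one_{\R_\pm}f$. Let $A_\pm$ and $B_\pm$ be the restrictions to $\pm\xi>0$ of $|\xi|^\sigma\hat{f^+}$ and $|\xi|^\sigma\hat{f^-}$, respectively. If $f\in C_c^\infty(\R\setminus\{0\})$, then $(i\xi)^{2\sigma}\hat{f^+}\,\overline{\hat{f^-}}$ extends holomorphically to the lower half-plane and decays rapidly there. Its integral vanishes, so
\[
e^{i\pi\sigma}\int A_+\overline{B_+}+e^{-i\pi\sigma}\int A_-\overline{B_-}=0 .
\]
By density this holds for all $f\in H^\sigma(\R)$. The cross terms in $|f|_\sigma^2=\|A_++B_+\|^2+\|A_-+B_-\|^2$ therefore add up to at least
\[
-4\sin(\pi\sigma)\|A_+\|\|B_+\|\ge-\|B_+\|^2-4\sin^2(\pi\sigma)\|A_+\|^2 .
\]
Hence
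\begin{equation}\label{eqn:line}
(1-4\sin^2\pi\sigma)\big(|P_+f^+|_\sigma^2+|P_-f^-|_\sigma^2\big)\le|f|_\sigma^2 .
\end{equation}

\emph{Step 2: the essential spectral radius of $Z$ on $H^\sigma(\T)$ is at most $c_\sigma$.} Suppose first that $f$ vanishes on a fixed neighborhood $U$ of $1/2$, and regard it as a function on $\R$ supported in $(-1/2,1/2)$. Then $f_0$ and $f_1$ are the periodizations of $2^{-1/2}f^\pm(\cdot/2)$. These three functions are supported in intervals of length less than one. The Fourier transform of $\one_{\R_\pm}(\xi)|\xi|^{2\sigma}$ is $\cO(|x|^{-1-2\sigma})$ away from the origin. So, by Poisson summation, the squared seminorms in question on $\R$ and on $\T$ differ by $\cO_U(\|f\|^2)$. Now \eqref{eqn:line} gives
\begin{equation}\label{eqn:away}
|Zf|_\sigma^2\le c_\sigma^2|f|_\sigma^2+C_U\|f\|^2 .
\end{equation}

To remove the support condition, let $\Theta(q)=(\sin^2\pi q+b)^\varepsilon$ with $b,\varepsilon>0$, and let $H(q)=\Theta(2q)/\Theta(q)$. The commutators $[\Theta,P_\pm]$ are smoothing, so $\Theta Z\Theta^{-1}-ZH$ is compact on $H^\sigma$. We have $0<H\le4^\varepsilon$ and $H(1/2)<b^\varepsilon$. Split $H$ smoothly into a part that vanishes near $1/2$ and is bounded by $4^\varepsilon$, and a part bounded by $b^\varepsilon$. The essential norm of a smooth multiplier on $H^\sigma$ is at most its supremum. Therefore \eqref{eqn:away} bounds the essential norm of $ZH$ by $4^\varepsilon c_\sigma+b^\varepsilon\|Z\|_{H^\sigma\to H^\sigma}$. Let $b\to0$, and then $\varepsilon\to0$.

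\emph{Step 3: $Z$ has no eigenvalue of modulus one on $H^\sigma$.} Suppose $Zf=\mu f$ with $|\mu|=1$. Then $Z'f=0$. With $f_\pm=P_\pm f$ and $c=\sqrt2\,\mu$, this gives
\begin{equation}\label{eqn:bound}
f(q)=cf_+(2q)\ \text{ on }(0,\tfrac12),\qquad f(q)=cf_-(2q)\ \text{ on }(\tfrac12,1).
\end{equation}
The functions $f_\pm$ extend holomorphically to $\pm\Im z>0$. By Cauchy--Schwarz, $|f_\pm(z)|\le C|\Im z|^{\sigma-1/2}$ for bounded $\Im z$. Define $G(z)=cf_+(2z)-f_+(z)$ in the upper half-plane, and $G=f_-$ in the lower one. By \eqref{eqn:bound} their $L^2$ boundary values agree on $(0,1/2)$, so $G$ is holomorphic for $0<\Re z<1/2$.

Since $c^{-j}f_+(2^{-j}z)=\cO_z(2^{-j\sigma})$, telescoping gives
\[
f_+(z)=\sum_{j\ge1}c^{-j}G(2^{-j}z),\qquad\Im z>0 .
\]
The $j$th term is holomorphic in the strip $0<\Re z<1$, and is locally bounded by $C2^{-j\sigma}|\Im z|^{\sigma-1/2}$. The series thus converges in $L^1_{\mathrm{loc}}$ on the strip, and $f_+$ continues holomorphically across $(0,1)$. The symmetric argument on $(-1,0)$ gives the same for $f_-$.

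In particular, $f$ extends holomorphically to a disc around $1/2$. On the upper half of the disc, this extension equals $cf_+(2z)$, because the two have the same boundary values to the left of $1/2$. So $f(q)=cf_+(2q)$ also holds just to the right of $1/2$. By \eqref{eqn:bound}, $f_+=f_-$ on an interval, and hence on $(0,1)$ by analyticity. As $f_+\perp f_-$, we get $f=0$.

\emph{Step 4: conclusion.} Fix $\sigma_0$ with $c_{\sigma_0}<1$. Since $Z$ is a contraction of $L^2$, Steps 2 and 3 show that its spectral radius $\vartheta$ on $H^{\sigma_0}$ is less than one. Since $c_\sigma=2^{-\sigma}(1+\cO(\sigma^2))$, we can choose $\sigma<\sigma_0$ with $\vartheta<c_\sigma<2^{-(1-\kappa)\sigma}$. The resolvent of $Z$ on $H^\sigma$ is meromorphic outside the disc of radius $c_\sigma$. Applied to a vector in the dense subspace $H^{\sigma_0}$, it is holomorphic there. So it has no poles there, and the spectral radius on $H^\sigma$ is at most $c_\sigma$.
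\end{proof}

\subsection{Escape from zero momentum}
Let $\Pi$ be the projection onto the frequencies $|\xi|<N/8$.

\begin{lem}\label{lem:BZ}
Fix $c>0$. If $f$ is a trigonometric polynomial of degree at most $P=N^{1-c}$ with $\|f\|\le1$, then
\[
\B\pi_Nf=\pi_N\Pi Zf+e(Ny/2)\,\Pi Z'f+\cO(N^{-c/4}).
\]
\end{lem}
\begin{proof}
Let $\delta'=(PN)^{-1/2}$ and $u\in\{0,1\}$. Since $\|f\|_\infty^2\le2P+1$, both $(1-\chi_{\delta'})f_u$ and its image under $\pi_{N/2}$ have norm $\cO((P\delta')^{1/2})=\cO(N^{-c/4})$. The Fourier coefficients of $\chi_{\delta'}f_u$ at $|\xi|\ge N/8$ have $\ell^1$ norm $\cO(N^{-\infty})$. Thus
\[
\pi_{N/2}f_u=\Pi P_+f_u+e(Ny/2)\,\Pi P_-f_u+\cO(N^{-c/4}).
\]
Insert this in \eqref{eqn:Bpi}.
\end{proof}

For the rest of the section fix $\eta$ and $M$, and use the parameters \eqref{eqn:param} with
\[
\ell=\eta k-1,\qquad v=\lfloor\ell/(100M)\rfloor .
\]
A unit vector in the range of $R_\eta$ has the form $\pi_Nf$, where $f$ is a trigonometric polynomial of degree at most $2^{k-\ell}$ and norm one.

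\begin{lem}\label{lem:exit}
For such $f$ there is $\varphi\in L^2(\T)$ with
\[
\B^K\pi_Nf=W\varphi+o(1),\qquad\sup_{|b|\le2^{-k+\ell/3}}\|\varphi(\cdot-b)-\varphi\|=o(1).
\]
\end{lem}
\begin{proof}
Let $\tau=\lfloor k-\ell/2\rfloor$. Lemma~\ref{lem:Z} with $\kappa=\eta/4$ gives
\[
\|Z^tf\|_{H^\sigma}+\|Z'Z^{t-1}f\|_{H^\sigma}\le C2^{\sigma(\tau-t-\ell/4)},\qquad1\le t\le\tau .
\]
So both functions are within $\cO(N^{-c})$ of their truncations to degree $2^{\tau-t}$, and $\|Z^\tau f\|=\cO(N^{-c})$. Let $\gamma_t$ be this truncation of $Z'Z^{t-1}f$. Applying Lemma~\ref{lem:BZ} $\tau$ times, we obtain
\[
\B^K\pi_Nf=\sum_{t=1}^\tau\B^{K-t}\big(e(Ny/2)\gamma_t\big)+\cO(kN^{-c}).
\]

Let $u=0\cdots01$ have length $t$, and let $\varphi_t$ be the function supported on $I_u$ with $(\varphi_t)_u=\gamma_t$. By \eqref{eqn:LT}, $\cL^t\varphi_t=e(Ny/2)\gamma_t$. Since $|\gamma_t|^2$ has degree less than $2^{K-t}$,
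\[
\|(1-\chi(2^Kq))\varphi_t\|^2=\|(1-\chi(2^{K-t}y))\gamma_t\|^2=\|\gamma_t\|^2\int(1-\chi)^2\le2\delta .
\]
Lemma~\ref{lem:prop} with $T=K-t$, followed by Lemma~\ref{lem:LW}, now gives
\[
\B^{K-t}\big(e(Ny/2)\gamma_t\big)=\cL^K\big(\chi(2^Kq)\varphi_t\big)+\cO(\delta^{1/2})=W\varphi_t+\cO(\delta^{1/2}).
\]
So $\varphi=\sum_t\varphi_t$ has the first property.

For the second, note that $\|\varphi_t\|_\infty^2\le3\cdot2^\tau$ and $\|\varphi_t'\|_{L^2(I_u)}\le2\pi2^\tau$. Hence $\|\varphi_t(\cdot-b)-\varphi_t\|\le C(2^\tau|b|)^{1/2}\le C2^{-\ell/12}$, and we sum over $t$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:return}}
Take $f$ and $\varphi$ as in Lemma~\ref{lem:exit}, and let $Q$ be either $(K-v/2,K]$ or $(K,K+v]$. We claim that for $0\le n\le M$,
\begin{equation}\label{eqn:norun}
\int\one\{\epsilon_i(q)\text{ is constant for }i\in Q\}\;|W^n\varphi|^2\,dq\to0 .
\end{equation}
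Apply Proposition~\ref{prop:cone} with $r=r_{1,1}$, choosing $J$ so that $j^*$ runs through the middle third of $Q$. Then $J\subset[k-\ell/4,\,K-(n-1)w-v]$. So the proposition applies, and $\varphi^j=\varphi+o(1)$ uniformly in $j$ by Lemma~\ref{lem:exit}.

Given $a\in\Z\setminus\{0\}$, choose $z\in\Z[\frac12]$ with $az\notin\Z$. Then $e((-3)^naz)\neq1$, and therefore $\E_j\int e(a2^{j^*}q)|W^n\varphi|^2\to0$. In other words, $2^{j^*}q\bmod1$ is asymptotically uniformly distributed. On the set in \eqref{eqn:norun} we have $|2^{j^*}q|_\T\le2^{-v/10}$ for all $j\in J$. This proves the claim.

We now show by induction that $\B^{nK}\pi_Nf=W^n\varphi+o(1)$, and that this vector is regular, for $1\le n\le M$. The identity holds for $n=1$. Suppose it holds for $n$. If $\xi\in[0,N)$ lies outside $[\delta N,(1-\delta)N]$, then the last $v-2$ letters of its word are equal. So the first condition in \eqref{eqn:reg} follows from \eqref{eqn:mass} and from \eqref{eqn:norun} for $n-1$, with the first choice of $Q$. The second condition follows from \eqref{eqn:norun} for $n$, with the second choice. Then \eqref{eqn:BW} gives the identity for $n+1$.

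Since $N^{-\eta}<\delta$, regularity implies $R_\eta\B^{nK}\pi_Nf\to0$. The sequence $f$ was arbitrary, so the proposition follows. \qed

\section{Quasimodes in the model, Proof of Proposition~\ref{prop:quasi}}\label{sec:quasi}

By \eqref{eqn:quasi}, $\B^t\psi=e^{it\theta}\psi+o(1)$ whenever $t=\cO(k)$. We will show that for every fixed $\eta\in(0,1)$,
\begin{equation}\label{eqn:psireg}
\|R_\eta\psi\|\to0\qquad\text{and}\qquad\max_{0\le T\le(1-\eta)k}\ \int_{|2^Tq|_\T\le N^{-\eta}}|\psi|^2\,dq\to0 .
\end{equation}

\subsection{The lines $p=0$ and $q=0$}
If $R_\eta\psi\ne0$, let $f=R_\eta\psi/\|R_\eta\psi\|$. By Proposition~\ref{prop:return}, the vectors $\B^{nK}f$, $0\le n\le M$, are asymptotically orthonormal. Each has an inner product with $\psi$ of modulus $\|R_\eta\psi\|+o(1)$. Bessel's inequality gives $(M+1)\|R_\eta\psi\|^2\le1+o(1)$. As $M$ is arbitrary, the first half of \eqref{eqn:psireg} follows.

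The Fourier matrices are symmetric, so $\hat F_N\B\hat F_N^{-1}$ is the transpose of $\B$. Hence $\overline{\hat F_N\psi}$ also satisfies \eqref{eqn:quasi}. Its Fourier coefficients are $\overline{\psi_x}$, and we obtain
\begin{equation}\label{eqn:q0}
\sum_{|x/N|_\T\le N^{-\eta}}|\psi_x|^2\to0\qquad\text{for every }\eta>0 .
\end{equation}

\subsection{Dyadic points of low order}
Let $d(\cdot,\cdot)$ be the distance in $\R/N\Z$. For $z\in\R/N\Z$, define the weight $\Theta_z(x)=(N^{1-\eta}+d(x,z))^{1/4}$. We claim that
\begin{equation}\label{eqn:weight}
\|\Theta_{2z}\B\Theta_z^{-1}\|\le C_0
\end{equation}
with an absolute constant $C_0$. By \eqref{eqn:bv}, $\B$ sends the position basis vector $e_x$ to $\sqrt2\,Pe_{2x}$. Here $P$ projects onto the lower or upper half of the frequencies, according to the half that contains $x$. Since $\Theta_{2z}(2x)\le2\Theta_z(x)$, it suffices to bound $\Theta_zP\Theta_z^{-1}-P$ uniformly in $z$.

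We have $|P_{xy}|\le C/(1+d(x,y))$. With $X=\Theta_z(x)^4$ and $Y=\Theta_z(y)^4$, we have $|X-Y|\le d(x,y)$, so the entries of this difference are at most $CY^{-1/4}\max(X,Y)^{-3/4}$. Schur's test with the weight $Y^{-1/2}$ proves \eqref{eqn:weight}.

Let $\psi^\flat$ be the restriction of $(\psi_x)$ to $\{x:|2^Tx/N|_\T\le N^{-\eta}\}$. It is a sum of at most $2^T$ vectors, each supported within $N^{1-\eta}$ of a point of $2^{-T}N\Z$. By \eqref{eqn:weight}, the part of $\B^T\psi^\flat$ outside $\{x:d(x,0)\le N^{1-\eta/2}\}$ has norm at most $2(2C_0)^TN^{-\eta/8}$. This tends to zero if $T\le c_0\eta k$, for a small absolute constant $c_0$. Together with \eqref{eqn:q0}, this gives
\begin{equation}\label{eqn:flat}
\|\psi^\flat\|^2=\langle\B^T\psi^\flat,\B^T\psi\rangle\to0,\qquad T\le c_0\eta k .
\end{equation}

To pass from sums to integrals, let
\[
H_\eta(q)=\Big|L^{-1}\sum_{\xi=0}^{L-1}e(\xi q)\Big|^2,\qquad L=\lfloor N^{\eta/2}\rfloor .
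\]
Then $0\le H_\eta\le1$, with $H_\eta=1-o(1)$ for $|q|_\T\le N^{-\eta}$ and $H_\eta=o(1)$ for $|q|_\T\ge N^{-\eta/4}$. For $T\le(1-\eta)k$, the polynomial $H_\eta(2^Tq)\,|(1-R_{\eta/4})\psi|^2$ has degree less than $N$, so its integral equals its mean over $N^{-1}\Z/\Z$. By \eqref{eqn:flat} with $\eta/4$ in place of $\eta$,
\begin{equation}\label{eqn:H}
\int H_\eta(2^Tq)\,|\psi|^2\,dq\to0
\end{equation}
provided that also $T\le c_0\eta k/4$. This proves the second half of \eqref{eqn:psireg} for such $T$.

\subsection{Dyadic points of all orders}
Fix $\eta$, and take $v=\lfloor\eta k/8\rfloor$ and $T_0\le c_0\eta k/40$. Let $H$ be a trigonometric polynomial with $|H|\le1$ and $2^{T_0}\deg H\le N^{1-\eta/2}$. Let $f=\psi+o(1)$ be the truncation of $\psi$ to the frequencies in $[\delta N,(1-\delta)N]$.

Lemma~\ref{lem:prop} applies with $T=T_0$ to both $f$ and $H(2^{T_0}q)f$. The cutoff errors are $o(1)$ by the case just proved, used with $\eta/10$. By \eqref{eqn:LT}, $\B^{T_0}(H(2^{T_0}q)f)=H\,\B^{T_0}f+o(1)$, and therefore
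\[
\int H(2^{T_0}q)\,|\psi|^2=\int H\,|\B^{T_0}\psi|^2+o(1)=\int H\,|\psi|^2+o(1).
\]
A bounded number of applications reduces \eqref{eqn:H} for any $T\le(1-\eta)k$ to the case $T=0$. This completes the proof of \eqref{eqn:psireg}.

\subsection{Conclusion}
By \eqref{eqn:psireg}, $\psi$ is regular for $v=\lfloor\eta k\rfloor$, for each fixed $\eta<1/4$. So $W\psi=e^{iK\theta}\psi+o(1)$ by \eqref{eqn:BW}. This remains true if $\eta\to0$ sufficiently slowly, which proves (i).

For (ii), it suffices to treat $a=e(lq+l'p)$. By the first half of \eqref{eqn:psireg},
\[
\langle\psi,\Op(a)\psi\rangle=\int\overline{\psi(y)}\,e(ly)\,\psi(y+l'/N)\,dy+o(1).
\]
Apply Lemma~\ref{lem:prop} to the truncation of $\psi$, with $v=\lfloor k/20\rfloor$ and $T=j$. It allows us to replace $\psi$ on the right by $\cL^jg$, where $g=\psi+o(1)$. Up to $\cO(N^{-\infty})$, the terms of \eqref{eqn:LT} have frequencies in disjoint intervals, whose gaps tend to infinity. On the $u$th interval, translation by $l'/N$ acts as $e(l'2^{-j}\bar u)+\cO(2^{-j})$. The integral is therefore
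\[
\sum_{u\in\{0,1\}^j}e(l'2^{-j}\bar u)\int_0^1e(ly)\,|g_u(y)|^2\,dy+o(1).
\]
Since $2^{-j}\bar u=0.u_ju_{j-1}\cdots u_1$, this is the formula in (ii). \qed

\section{Quantum unique ergodicity}\label{sec:que}

\subsection{Proof of Theorem~\ref{thm:que}}
Choose $v=o(k)$ as in Proposition~\ref{prop:quasi}(i), and let $J=[k/3,2k/3]\cap\Z$. Let $\Omega=\{0,1\}^\Z$, with the uniform Bernoulli measure $\nu_0$. For $F\in C(\Omega)$, let $F^{(j)}$ be multiplication by $F((\epsilon_{j+i}(q))_{i\in\Z})$. By separability, any subsequence has a further subsequence along which all the limits below exist. We work along such a subsequence.

\subsubsection{Limit correlations}
Define a probability measure $\nu$ on $\Omega$ by
\[
\int F\,d\nu=\lim\E_j\langle\psi,F^{(j)}\psi\rangle .
\]
It is shift invariant because of the average over $j$. The coding $x\mapsto(0.x_1x_2\cdots,\,0.x_0x_{-1}\cdots)$ maps $\nu_0$ to Lebesgue measure on $\T^2$. By Proposition~\ref{prop:quasi}(ii), it is enough to prove that $\nu=\nu_0$.

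Let $E\subset\Omega$ be the set of points whose forward orbit under the shift is not equidistributed for $\nu_0$. It is shift invariant, contains the two constant sequences, and has $\nu_0(E)=0$. Put $\rho=\nu(E)$. By invariance and dominated convergence, the restriction of $\nu$ to $\Omega\setminus E$ is $(1-\rho)\nu_0$. So we must show that $\rho=0$.

Fix $d$, and let $\Lambda_d\cong\Z^2$ be the coordinate plane containing the vectors $r_{d,i}$. For $(n,\lambda)\in\Z\times\Lambda_d$ and $F,G\in C(\Omega)$, set
\[
V^j_{n,\lambda}F=W^{-n}F^{(j+nw+\iota(\lambda))}W^n\psi,\qquad
\Gamma_{n,\lambda}(F,G)=\lim\E_j\langle V^j_{n,\lambda}F,\,V^j_{0,0}G\rangle .
\]
Up to $o(1)$, $W\psi$ is a unimodular multiple of $\psi$, and $\E_j$ is invariant under shifts of size $o(k)$. It follows that
\begin{equation}\label{eqn:stat}
\lim\E_j\langle V^j_{n,\lambda}F,\,V^j_{n',\lambda'}G\rangle=\Gamma_{n-n',\lambda-\lambda'}(F,G),
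\qquad|\Gamma_{n,\lambda}(F,G)|\le\|F\|_{L^2(\nu)}\|G\|_{L^2(\nu)} .
\end{equation}
The forms $\Gamma_{n,\lambda}$ thus extend to $L^2(\nu)$, and $(n,\lambda)\mapsto\Gamma_{n,\lambda}(F,F)$ is positive definite for every $F\in L^2(\nu)$. The forms are invariant under a simultaneous shift of $F$ and $G$. Also, $\Gamma_{n,\lambda}(1,G)=\int G\,d\nu$ and $\Gamma_{n,\lambda}(F,1)=\int\overline F\,d\nu$.

\subsubsection{The singular part does not recur on a ray}
We claim that for $r=r_{d,i}$,
\begin{equation}\label{eqn:ces}
\lim_{M\to\infty}\frac1M\sum_{n=0}^{M-1}\big|\Gamma_{n+1,-nr}(\one_E,\one_E)\big|=0 .
\end{equation}
For $a\in\Z[\frac12]$, define continuous functions on $\Omega$ by
\[
\mathsf Q_a(x)=\prod_{i\in\Z}e(ax_i2^{-i}),\qquad\mathsf P_a(x)=\prod_{i\in\Z}e(ax_i2^{i-1}).
\]
Each family is a group under multiplication and is orthonormal in $L^2(\nu_0)$. Each distinguishes a sequence without a constant tail from every other sequence. The nonconstant sequences with a constant tail are null for any invariant probability measure, by Poincar\'e recurrence, and $\one_E$ has the same value at the two constant sequences. So $\one_E$ is $(\nu+\nu_0)$-almost everywhere a Borel function of either family. By Stone--Weierstrass, it is a limit in $L^2(\nu+\nu_0)$ of finite linear combinations of either family.

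Since $\nu_0(E)=0$, the constant terms of these combinations tend to zero. It therefore suffices to prove \eqref{eqn:ces} with the second $\one_E$ replaced by $\mathsf P_z$, where $z\ne0$.

The operator $\mathsf P_z^{(j)}$ multiplies by $e(z2^{-j}\bar u)$ on $I_u$, for $u\in\{0,1\}^K$. If $\xi$ has word $u$, this number is $e(z2^{-j-w}\xi)+o(1)$. Hence
\[
W\mathsf P_z^{(j)}\psi=(W\psi)(\cdot+z2^{-j-w})+o(1).
\]
Given $\varepsilon>0$, choose a finite sum $F=\sum_ac_a\mathsf Q_a$ with $\|F-\one_E\|_{L^2(\nu+\nu_0)}<\varepsilon$. Then $\sum_a|c_a|^2<\varepsilon^2$. Use Cauchy--Schwarz, and then Proposition~\ref{prop:cone} with $\varphi=W\psi$, the interval $J+w$, and $-z$ in place of $z$. This gives
\begin{align}
|\Gamma_{n+1,-nr}(F,\mathsf P_z)|^2&\le\lim\E_j\big\|F^{(j+(n+1)w-n\iota(r))}\,W^{n+1}\mathsf P_z^{(j)}\psi\big\|^2\notag\\
&=\sum_{a,a'}c_a\overline{c_{a'}}\;e\big(-(-3)^n(a-a')z\big)\int\mathsf Q_{a-a'}\,d\nu .\label{eqn:aff}
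\end{align}

The shift fixes $\one_E$ and takes $\mathsf P_z$ to $\mathsf P_{z/2}$. So $\Gamma_{n+1,-nr}(\one_E,\mathsf P_z)$ does not change when $z$ is halved. We may thus assume that each of the finitely many numbers $(a-a')z$ with $a\ne a'$ has denominator at least $8$.

Modulo any power of two, $(-3)^n$ runs periodically through all residues congruent to $1$ modulo $4$. The terms of \eqref{eqn:aff} with $a\ne a'$ therefore have mean zero in $n$, and the mean of \eqref{eqn:aff} is $\sum_a|c_a|^2<\varepsilon^2$. By \eqref{eqn:stat}, the upper limit of the averages of $|\Gamma_{n+1,-nr}(\one_E,\mathsf P_z)|$ is at most $2\varepsilon$. This proves \eqref{eqn:ces}.

\subsubsection{Positivity}
The function $\Gamma_{n,\lambda}(\one_E,\one_E)-\rho^2=\Gamma_{n,\lambda}(\one_E-\rho,\one_E-\rho)$ is positive definite. By Bochner's theorem, there is a positive measure $\varsigma$ on $\T\times\T^2$, of total mass $\rho-\rho^2$, such that
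\[
\Gamma_{n,\lambda}(\one_E,\one_E)-\rho^2=\int e(n\alpha+\beta\cdot\lambda)\,d\varsigma(\alpha,\beta).
\]
Evaluate this at $(n+1,-nr_{d,i})$ and average over $n$. By \eqref{eqn:ces},
\[
-\rho^2=\int_{\{\beta\cdot r_{d,i}=\alpha\}}e(\alpha)\,d\varsigma,\qquad1\le i\le d .
\]
Now sum over $i$ and take real parts. Points with $\alpha=0$ make a nonnegative contribution. By Lemma~\ref{lem:taps}(ii), a point with $\alpha\neq0$ belongs to at most three of the domains of integration. Hence $-d\rho^2\ge-3(\rho-\rho^2)$, that is,
\[
\rho\le\frac3{d+3}.
\]
Since $D\to\infty$, the integer $d$ is arbitrary. So $\rho=0$. \qed

\subsection{Proof of Corollary~\ref{cor:main}}
Part (i) holds because unit vectors in the range of $P_{I(N)}$ satisfy \eqref{eqn:quasi}, and the norm of an operator is at most twice its numerical radius.

For (ii), note that subsequences of admissible sequences are admissible. So Theorem~\ref{thm:que} implies that for each $\varepsilon>0$ there is $C_\varepsilon$ such that, for large $N$ and all $\psi$ and $\theta$,
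\[
|\langle\psi,\Op(a)\psi\rangle|\le\varepsilon\|\psi\|^2+C_\varepsilon(\log N)^2\|(\B-e^{i\theta})\psi\|^2 .
\]
Given a unit vector $f$ and a real function $b\in C_c^\infty(0,1)$, apply this to
\begin{equation}\label{eqn:psitheta}
\psi_\theta=T^{-1/2}\sum_tb(t/T)\,e^{-it\theta}\,\B^tf
\end{equation}
and average over $\theta$. We obtain
\[
\Big|\frac1T\sum_tb(t/T)^2\,\langle\B^tf,\Op(a)\B^tf\rangle\Big|\le\varepsilon\|b\|_\infty^2+\cO_{\varepsilon,b}\big((\log N)^2/T^2\big),
\]
uniformly in $f$. Taking $0\le b\le1$ close to $1$ in $L^2(0,1)$ proves (ii). \qed

\begin{rmk}[optimality of the width]\label{rmk:sharp}
The construction of scarred logarithmic quasimodes in \cite{Br,EN} carries over as follows. Let $f$ be the coherent state at the period two point $(1/3,2/3)$, and let $T=\lfloor k/4\rfloor$. By \cite[Proposition~4.2]{Shou}, for $0\le t\le T$ the state $\B^tf$ is, up to a phase and $\cO(N^{-\infty})$, a squeezed coherent state centered on this orbit, of width $\cO(N^{-1/4})$ in position.

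For a fixed $b\neq0$ in \eqref{eqn:psitheta}, the averages over $\theta$ of $\|\psi_\theta\|^2$ and $T^2\|(\B-e^{i\theta})\psi_\theta\|^2$ are both of order one. So some $\psi_\theta$ has norm at least $c$ and is a quasimode of width $C/\log N$. Let $\psi$ be its normalization. It is concentrated near the positions $1/3$ and $2/3$, and half of its mass lies in a spectral arc of length $C/\log N$.

For $\kappa\in(0,1)$, some arc $I$ of length $\kappa/\log N$ then has $\|P_I\psi\|^2\ge c\kappa$. The unit vectors $P_I\psi/\|P_I\psi\|$ have overlap $\|P_I\psi\|$ with $\psi$. They therefore give mass at least $c\kappa-o(1)$ to every neighborhood of these two positions, and do not equidistribute.
\end{rmk}

\end{document}
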